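# Strong functoriality for automorphic representations of classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Langlands' functoriality conjecture, with local $L$-parameters matching at every place, for the standard transfer from symplectic, special orthogonal and unitary groups over a number field to general linear groups. The group need not be quasi-split, and the automorphic representation is arbitrary. The main step is a lower bound, in the closure ordering, for the $L$-parameter of each local component. For quasi-split symplectic, odd orthogonal and unitary groups, this bound characterizes the global $L$-packets that contain an automorphic representation. As applications, we obtain endoscopic transfer to these groups at all places, and finiteness of the poles of completed Rankin–Selberg $L$-functions.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$, and let $H$ be a connected reductive group over $F$. An automorphic representation of $H(\mathbb A)$ is an irreducible subquotient $\pi=\otimes_v\pi_v$ of the space of automorphic forms. Where the local Langlands correspondence is known, each $\pi_v$ has an $L$-parameter $\phi_{\pi_v}$. The original form of functoriality concerns all these parameters at once.

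**Conjecture 1.1** ([Lan70], [Bor79, §17]). *Let $H'$ be quasi-split and let $r:{}^LH\to{}^LH'$ be an $L$-homomorphism. For every automorphic representation $\pi$ of $H(\mathbb A)$, there is an automorphic representation $\pi'$ of $H'(\mathbb A)$ with $\phi_{\pi'_v}=r\circ\phi_{\pi_v}$ at every place $v$.*

Such a $\pi'$ is a *strong transfer* of $\pi$. A *weak transfer* only has to match at almost all places.

Let $E$ be $F$ or a quadratic extension of $F$. By a *classical group* we mean $G=\mathrm{Sp}(V)$, $\mathrm{SO}(V)$ or $\mathrm U(V)$, where $V$ is a non-degenerate symplectic, quadratic or Hermitian space over $E$ of any Witt index. Let
$$\xi:{}^LG\longrightarrow{}^L(\mathrm{Res}_{E/F}\mathrm{GL}_N)$$
be the standard embedding. Transfers along $\xi$ were constructed for generic cuspidal representations of split groups in [CKPSS04]. Weak transfers for general representations come from the work of Arthur and Mok ([Art13, Mok15]); see [Shi24] for non-quasi-split groups and [CFK24] for another method. A discrete automorphic representation $\pi$ has a global Arthur parameter $\psi=\boxplus_i\,\tau_i\boxtimes S_{b_i}$, and a weak transfer of $\pi$ is the isobaric sum
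$$\Sigma_\psi=\boxplus_i\left(\tau_i|\cdot|^{\frac{b_i-1}2}\boxplus\tau_i|\cdot|^{\frac{b_i-3}2}\boxplus\cdots\boxplus\tau_i|\cdot|^{\frac{1-b_i}2}\right).\tag{1.1}$$

For quasi-split $G$, this transfer is known to be strong when all $b_i=1$. In general it is not strong, because the members of a local Arthur packet have different $L$-parameters. For example, a holomorphic Saito–Kurokawa representation of $\mathrm{SO}_5$ has $\Sigma_\psi=\tau\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$, but is a discrete series at infinity. Its strong transfer is automorphic but not isobaric ([Lan79b, §3], [Sch05]). As far as we know, Conjecture 1.1 for $\xi$ has remained open for general non-tempered representations. We prove it here.

Write $L(\phi)$ for the irreducible representation of a general linear group with parameter $\phi$.

**Theorem 1.2** (§5.3). *Let $G$ be a classical group over $F$ and let $\pi$ be any automorphic representation of $G(\mathbb A)$. Then $\otimes_vL(\xi\circ\phi_{\pi_v})$ is an automorphic representation of $\mathrm{GL}_N(\mathbb A_E)$.*

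For even orthogonal groups, we take $\phi_{\pi_v}$ up to outer automorphism, which does not affect $\xi\circ\phi_{\pi_v}$.

Theorem 1.2 follows from a description of the local parameters of automorphic representations. A *global parameter* of $G$ is a formal sum $\Sigma$ of cuspidal representations of general linear groups with the appropriate self-duality (Definition 5.1). We denote the closure ordering on local parameters by $\geq_C$ (Definition 2.1).

**Theorem 1.3** (§§5.2, 6.1). *Let $G$ be a classical group over $F$.*

1. *For every automorphic representation $\pi$ of $G(\mathbb A)$, there is a unique global parameter $\Sigma_\pi$ such that $\phi_{\pi_v}\geq_C\Sigma_{\pi,v}$ at every place $v$. Equality holds at almost all places.*
2. *Suppose that $G$ is quasi-split and not even orthogonal. Let $\Sigma$ be a global parameter, and let $\phi_v\geq_C\Sigma_v$ be local parameters of $G$, with equality at almost all places. Then some automorphic representation $\pi$ of $G(\mathbb A)$ has $\phi_{\pi_v}=\phi_v$ for all $v$.*

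The local counterpart of Part (1) is the closure ordering conjecture, which predicts that $\phi_\pi\geq_C\phi_\psi$ for $\pi$ in a local Arthur packet $\Pi_\psi$. Hazeltine, Liu, Lo and Zhang proved it for $p$-adic $\mathrm{Sp}_{2n}$ and split $\mathrm{SO}_{2n+1}$ ([HLLZ25]). Even orthogonal groups are treated in [HLL26]. It also follows from the comparison of Arthur packets with microlocal packets, proved for real groups in [AAM24, AM22], and for $p$-adic groups in [CHL+26] under a twisted Kazhdan–Lusztig hypothesis.

We establish this inequality for stable characters and show that it survives parabolic induction and endoscopic transfer. It then passes to automorphic representations through the stable trace formula, by the positivity argument used for weak transfer in [Art13, §3.4] and [Shi24]. Thus we need no Arthur packets for non-quasi-split groups. On $\mathrm{GL}_N$, the inequality says that $L(\xi\circ\phi_{\pi_v})$ occurs in the representation induced from the summands of $\Sigma_\pi$. This is precisely Langlands' criterion for automorphy.

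Theorem 1.3 also gives cases of Conjecture 1.1 in which the target is classical.

**Theorem 1.4** (§6.2). *Let $G$ be a quasi-split symplectic, odd special orthogonal or unitary group. Let $H=H_1\times H_2$ be a product of classical groups whose quasi-split inner form is an elliptic endoscopic group of $G$. Then every automorphic representation of $H(\mathbb A)$ has a strong transfer to $G(\mathbb A)$.*

This includes the transfer from any odd special orthogonal or unitary group to its quasi-split inner form.

**Corollary 1.5** (§6.2). *Let $\pi,\pi'$ be automorphic representations of two classical groups attached to the same $E/F$. Put $L(s,\pi\times\pi')=\prod_vL(s,\xi\phi_{\pi_v}\otimes\xi\phi_{\pi'_v})$, the product being over all places. This function is an entire multiple of $L(s,\Sigma_\pi\times\Sigma_{\pi'})$. In particular, it has only finitely many poles.*

We use the endoscopic classification throughout. Its last outstanding inputs are supplied by the preprints [AGIKMS24] and [HD26]. We do not treat inner forms defined by non-commutative division algebras.

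The paper is organized as follows. Section 2 collects the local results that we quote. Sections 3 and 4 treat parabolic induction and endoscopic transfer. Section 5 proves Theorem 1.3(1) and Theorem 1.2, and Section 6 proves the remaining statements.

## 2. Notation and preliminaries

In §§2–4, $k$ is a local field of characteristic zero. The group $G$ is a classical group over $k$, defined by a form over $k'$, where $k'$ is $k$ or a quadratic extension. We also allow $k'=k\times k$, in which case $G$ is treated as $\mathrm{GL}_N$ over $k$.

A *constituent* is an irreducible subquotient. We write $\times$ and $\rtimes$ for normalized parabolic induction, and $M(\pi)$ for the standard module with Langlands quotient $\pi$. For general linear groups we put $M(\phi)=M(L(\phi))$. A star denotes the conjugate dual with respect to $k'/k$. The split group $\mathrm{SO}_2$ is regarded as $\mathrm{GL}_1\times\mathrm{SO}_0$.

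### 2.1. $L$-parameters

Let $\Phi(G)$ be the set of $L$-parameters of the quasi-split inner form of $G$, taken modulo the outer automorphism if $G$ is even orthogonal. Composition with $\xi$ is injective on $\Phi(G)$ ([GGP12, Theorem 8.1]), so we usually omit $\xi$.

Suppose that $k$ is non-Archimedean. We view a parameter as a Frobenius-semisimple Weil–Deligne representation $\phi=(\lambda_\phi,X_\phi)$ of $k'$, with
$$\lambda_\phi(w)X_\phi\lambda_\phi(w)^{-1}=|w|X_\phi,$$
and we put $\lambda_\pi=\lambda_{\phi_\pi}$. Bounded irreducible representations $\rho$ of $W_{k'}$ are identified with unitary supercuspidal representations.

Let $[x,y]_\rho$ be the indecomposable parameter with composition factors $\rho|\cdot|^x,\rho|\cdot|^{x-1},\dots,\rho|\cdot|^y$. The first factor is a subobject and the last is a quotient. We set $[x,x+1]_\rho=0$. The representation $L([x,y]_\rho)$ is the essentially discrete series subrepresentation of $\rho|\cdot|^x\times\cdots\times\rho|\cdot|^y$.

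For an irreducible representation $\tau$ of a general linear group, $e(\tau)$ denotes the real number such that $\tau|\cdot|^{-e(\tau)}$ has unitary central character. Thus $e(L([x,y]_\rho))=(x+y)/2$.

A tempered parameter is a sum of parameters $[j,-j]_\rho$. It is determined by $\lambda_\phi$: the multiplicity of $[j,-j]_\rho$ is the multiplicity of $\rho|\cdot|^j$ in $\lambda_\phi$ minus that of $\rho|\cdot|^{j+1}$.

The map $\pi\mapsto\phi_\pi$ is due to Langlands in the Archimedean case, and to [Art13, Mok15, KMSW14, MR18, Ish24] otherwise. See [Pen25a, §2] for a summary in the non-quasi-split cases. We need two of its properties.

**(L1)** Let $\delta_1,\dots,\delta_r$ be essentially discrete series and let $\sigma$ be tempered. In the Grothendieck group, $\delta_1\times\cdots\times\delta_r\rtimes\sigma$ is a sum of standard modules $M(\pi)$ with
$$\phi_\pi=\phi_\sigma\oplus\bigoplus_i(\phi_{\delta_i}\oplus\phi_{\delta_i}^*).\tag{2.1}$$
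Every standard module occurs in such a sum with $\sigma$ a discrete series. Tempered representations have tempered parameters. Each indecomposable summand of the parameter of a discrete series is fixed by $*$.

**(L2)** ([Moe14, MR18]; see [Pen25a, §2].) For non-Archimedean $k$, the map $\pi\mapsto\lambda_\pi$ respects cuspidal support. That is, if $\pi$ is a constituent of $\tau\rtimes\pi_0$, or if $\tau\otimes\pi_0$ is a constituent of a Jacquet module of $\pi$, then $\lambda_\pi=\lambda_\tau\oplus\lambda_{\pi_0}\oplus\lambda_\tau^*$.

### 2.2. Endoscopy

Let $\mathcal H(G)$ be the Hecke algebra of $G(k)$. If $G$ is even orthogonal, we keep only the functions invariant under conjugation by a fixed reflection, as in [Art13]. Irreducible characters are linearly independent on $\mathcal H(G)$ up to this conjugation, which does not change $\phi_\pi$.

We allow the irreducible summands of a local Arthur parameter $\psi$ to be twisted by real powers of $|\cdot|$, as is needed for localizations of global parameters. The associated $L$-parameter is $\phi_\psi(w)=\psi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$.

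**(E1)** ([Art13, §2.2], [Mok15, §§3.2, 8.2].) Let $G$ be quasi-split, with $k'$ a field.

- Each $\phi\in\Phi(G)$ has a stable virtual character $\Theta_\phi$. It is a non-empty sum, with positive coefficients, of the characters of the $M(\pi)$ with $\phi_\pi=\phi$. Its twisted transfer to $\mathrm{GL}_N$ is the twisted character of $M(\phi)$.
- Each $\psi$ has a stable virtual character $\Theta_\psi$, which is a finite linear combination of the $\Theta_\phi$. If $\psi$ is bounded on $W_{k'}$, its twisted transfer is the twisted character of $L(\phi_\psi)$.
- If $\psi=\psi_1\oplus\psi_0\oplus\psi_1^*$ with $\psi_1$ irreducible, then $\Theta_\psi=L(\phi_{\psi_1})\rtimes\Theta_{\psi_0}$.

For $G=\mathrm{GL}_N$, we let $\Theta_\phi$ be the character of $M(\phi)$. We let $\Theta_\psi$ be the character of the product of the $L(\phi_{\psi_i})$ over the irreducible summands $\psi_i$ of $\psi$.

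The endoscopic groups that we need are products $G'=G_1\times G_2$ of quasi-split classical groups. Their $L$-embeddings act on parameters by
$$(\phi_1,\phi_2)\longmapsto\phi_1\eta_1\oplus\phi_2\eta_2,\tag{2.2}$$
where $\eta_1,\eta_2$ are fixed unitary characters.

The transfer $f^{G'}$ of $f\in\mathcal H(G)$ can be taken invariant under the outer automorphism of each even orthogonal factor of $G'$. Indeed, the transfer factor of a matching pair depends only on its classes under the full orthogonal groups ([Wal10]; compare [Art13, §2.1]).

**(E2)** Let $G$ be any classical group and let $\phi_1,\phi_2$ be tempered. Then $f\mapsto(\Theta_{\phi_1}\otimes\Theta_{\phi_2})(f^{G'})$ is a linear combination, possibly zero, of irreducible characters with parameter (2.2).

This is a weak form of the tempered endoscopic character identities. They are proved in [She08] for real groups, and in [Art13, Mok15, KMSW14, MR18, Ish24, Pen25b] for $p$-adic groups. For complex groups and for $\mathrm{GL}_N$, they reduce to parabolic descent.

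### 2.3. The closure ordering

**Definition 2.1.** Let $\phi,\phi'\in\Phi(G)$.

1. For non-Archimedean $k$, we write $\phi'\geq_C\phi$ if $\lambda_{\phi'}=\lambda_\phi=\lambda$ and $X_\phi$ lies in the closure of the orbit of $X_{\phi'}$ under the centralizer of $\lambda$ in $\mathrm{GL}_N(\mathbb C)$.
2. For Archimedean $k$, parameters correspond to $\widehat G$-orbits $C_\phi$ in the geometric parameter space of [ABV92, Chapter 6], with complex groups viewed as real groups. We write $\phi'\geq_C\phi$ if $C_\phi\subseteq\overline{C_{\phi'}}$. In the even orthogonal case, this is required for some choice of representatives.

The same definitions apply to general linear groups. In all cases $\geq_C$ is a partial order. For direct sums of $p$-adic parameters, the next lemma appears in [HLLZ25, §4.1].

**Lemma 2.2.** *The following operations preserve $\geq_C$ in each variable: composition with $\xi$; the Levi map $(\phi_1,\phi_0)\mapsto\phi_1\oplus\phi_0\oplus\phi_1^*$; the map (2.2); and the tensor product of parameters of general linear groups.*

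*Proof.* Each operation is induced by an equivariant morphism of varieties. In the non-Archimedean case this is a linear map on monodromy operators. In the Archimedean case it is the morphism attached to an $L$-homomorphism in [ABV92, Chapter 6]. The characters $\eta_i$ do not affect that construction, since they only translate the infinitesimal character by an element centralizing the image of $\widehat{G'}$. ∎

### 2.4. Constituents of standard modules

**Theorem 2.3.** *Suppose that $k$ is Archimedean, or that $G$ is quasi-split and not even orthogonal. The irreducible representations $\pi$ of the pure inner forms of $G$ correspond bijectively to pairs $(C_{\phi_\pi},\mathcal L_\pi)$. Here $C_{\phi_\pi}$ is an orbit in the geometric parameter space of $G$ (its Vogan variety if $k$ is $p$-adic), and $\mathcal L_\pi$ is an irreducible equivariant local system on it. The multiplicity of $\pi'$ in $M(\pi)$ equals the multiplicity of $\mathcal L_\pi$ in*
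$$\bigoplus_i\mathcal H^i\big(\mathrm{IC}(\mathcal L_{\pi'})\big)\big|_{C_{\phi_\pi}}.$$
*If $G$ is quasi-split and $M(\pi)$ has a constituent that is generic for the Whittaker datum normalizing the bijection, then $\mathcal L_\pi$ is trivial.*

The Archimedean case is [ABV92, Corollary 1.25 and Chapter 14], together with the parity vanishing of [LV83]. The $p$-adic multiplicity formula is [Sol25, Theorems D and E]. The parametrization used there agrees with the endoscopic one by [AMS22, Theorem D], so the last assertion follows from [Ato17].

For these $p$-adic groups, the closure ordering on the Vogan variety agrees with Definition 2.1. This is [CO26, Lemma 10.2], which rests on [BC21].

**Corollary 2.4.**

1. *For a general linear group over any $k$, the representation $L(\phi')$ is a constituent of $M(\phi)$ if and only if $\phi'\geq_C\phi$.*
2. *Let $G$ be quasi-split and not even orthogonal, and suppose that $M(\pi)$ has a generic constituent. Then every $\phi'\in\Phi(G)$ with $\phi'\geq_C\phi_\pi$ is the parameter of a constituent of $M(\pi)$.*

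*Proof.* Consider the intersection complex of the trivial local system on $C_{\phi'}$. It is supported on $\overline{C_{\phi'}}$, and its lowest cohomology sheaf contains the constant equivariant sheaf on $\overline{C_{\phi'}}$. Theorem 2.3, for a suitable Whittaker datum, now gives (2). It also gives (1), since all irreducible equivariant local systems are trivial for general linear groups. ∎

The $p$-adic case of (1) is Zelevinsky's theorem ([Zel80, Zel81]).

## 3. Parabolic induction and the closure ordering

This section proves the following statement for all classical groups.

**Proposition 3.1.** *Let $\tau_1,\dots,\tau_r,\pi_0$ be irreducible. Every constituent $\pi$ of $\tau_1\times\cdots\times\tau_r\rtimes\pi_0$ satisfies*
$$\phi_\pi\geq_C\phi_{\pi_0}\oplus\bigoplus_i(\phi_{\tau_i}\oplus\phi_{\tau_i}^*).$$

This is a known consequence of Kazhdan–Lusztig multiplicity formulas; see also [HLLS24, §5]. We give a direct $p$-adic proof that treats all forms of $G$ together. The first lemma is in the spirit of the generic extensions of [Rei01].

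Let $\mathcal C(\phi)$ be the set of constituents of all the representations $\delta_1\times\cdots\times\delta_r\rtimes\sigma$ in (L1) for which the right side of (2.1) is $\phi$. By (L1), we get the same set if $\sigma$ is required to be a discrete series.

In the next three lemmas, $k$ is non-Archimedean and $k'$ is a field. If $G$ is even orthogonal, we work with $\mathrm O(V)$ and assign to an irreducible representation the parameter of any constituent of its restriction. Parabolic subgroups are the stabilizers of isotropic flags. In particular, split $\mathrm O_2$ has no discrete series.

**Lemma 3.2.** *Let $\phi_i$, for $1\leq i\leq r$, be a tempered parameter twisted by $|\cdot|^{e_i}$, where $e_1\leq\cdots\leq e_r$. Suppose that $\phi$ has a filtration $0=A_0\subseteq\cdots\subseteq A_r=\phi$ by Weil–Deligne subrepresentations, with $\lambda_{A_i/A_{i-1}}=\lambda_{\phi_i}$. Then $\bigoplus_i\phi_i\geq_C\phi$.*

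*Proof.* Since $\lambda=\lambda_\phi$ is semisimple, we may identify its space with $\bigoplus_iW_i$, where $W_i$ is the space of $\phi_i$ and $A_j=\bigoplus_{i\leq j}W_i$. Put
$$\mathfrak p=\bigoplus_{i\leq j}\mathrm{Hom}(W_j,W_i).$$
Let $\mathfrak p_0$ and $\mathfrak p_1$ be the subspaces of $\mathfrak p$ on which the Weil group acts by $1$ and by $|\cdot|$, respectively. Both $X_\phi$ and $X_0=\bigoplus_iX_{\phi_i}$ lie in $\mathfrak p_1$.

The operator $\mathrm{ad}\,X_0$ on $\mathfrak p$ is the monodromy operator of $\bigoplus_{i\leq j}\phi_j^\vee\otimes\phi_i$. This parameter is a sum of parameters $[x,y]_\rho$ with $x+y=2(e_i-e_j)\leq0$. If such a summand contains $|\cdot|$, then $\rho=1$, $x\geq1$ and $y\leq-1$. It therefore also contains the trivial character, which the monodromy maps onto $|\cdot|$.

Hence $\mathrm{ad}\,X_0:\mathfrak p_0\to\mathfrak p_1$ is surjective. The orbit of $X_0$ under the unit group of $\mathfrak p_0$ is thus open and dense in $\mathfrak p_1$, and its closure contains $X_\phi$. ∎

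The next lemma is familiar from [MT02, Moe14]. We deduce it from (L1) and (L2).

**Lemma 3.3.** *Let $\sigma$ be a discrete series, and let $\rho|\cdot|^x\otimes\sigma'$ be a constituent of a Jacquet module of $\sigma$, with $\rho$ unitary supercuspidal. Then $\rho^*=\rho$ and $\sigma'$ is tempered. Moreover, $\phi_{\sigma'}$ is obtained from $\phi_\sigma$ by replacing a summand $[x,-x]_\rho$ with $[x-1,1-x]_\rho$.*

*Proof.* By (L2), $\rho|\cdot|^x$ occurs in $\lambda_\sigma$. Hence $\rho^*=\rho$ and $x\in\frac12\mathbb Z$. Casselman's criterion gives $x>0$.

Suppose that $\sigma'$ is not tempered. Then one of its Jacquet modules has a constituent $\delta\otimes\sigma''$ with $e(\delta)<0$. By transitivity, there is a constituent $\tau\otimes\sigma''$ of a Jacquet module of $\sigma$ such that $\rho|\cdot|^x\otimes\delta$ occurs in a Jacquet module of $\tau$.

Embed $\tau$ in a product $\delta_1\times\cdots\times\delta_m$ of essentially discrete series with $e(\delta_1)\leq\cdots\leq e(\delta_m)$. Casselman's criterion gives $e(\delta_1)>0$. By (L2), all exponents in the cuspidal support of $\tau$ lie in $\frac12\mathbb Z$. Hence $e(\delta_i)\geq\frac12$ for every $i$.

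By the geometric lemma, $\delta$ is a constituent of the product obtained by removing the first term of the segment of one $\delta_i$. This either deletes $\delta_i$ or lowers $e(\delta_i)$ by $\frac12$. Thus $e(\delta)\geq0$, a contradiction.

So $\sigma'$ is tempered. By (L2), the tempered parameters $\phi_\sigma\oplus[x-1,1-x]_\rho$ and $\phi_{\sigma'}\oplus[x,-x]_\rho$ have the same $\lambda$. They are therefore equal, which gives the last assertion. ∎

**Lemma 3.4.** *Let $\pi\in\mathcal C(\phi)$, and let $\varrho\otimes\pi_1$ be a constituent of a Jacquet module of $\pi$, with $\varrho$ supercuspidal. Then there are Weil–Deligne subrepresentations $A\subseteq B\subseteq\phi$ such that*
$$A\cong\varrho,\qquad \phi/B\cong\varrho^*,\qquad \pi_1\in\mathcal C(B/A).$$

*Proof.* Realize $\pi$ as a constituent of $\delta_1\times\cdots\times\delta_r\rtimes\sigma$, with $\sigma$ a discrete series and total parameter $\phi$. Apply Tadić's formula ([Tad95], [MT02, §§1, 15]). It shows that $\pi_1$ is a constituent of a product obtained by one of three changes:

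- a parameter $\phi_{\delta_i}=[x,y]_\rho$ becomes $[x-1,y]_\rho$, and $\varrho=\rho|\cdot|^x$;
- a parameter $\phi_{\delta_i}=[x,y]_\rho$ becomes $[x,y+1]_\rho$, and $\varrho=\rho^*|\cdot|^{-y}$;
- $\sigma$ becomes $\sigma'$, where $\varrho\otimes\sigma'$ occurs in a Jacquet module of $\sigma$.

In the first case, take for $A$ the irreducible subobject of $\phi_{\delta_i}$, and for $\phi/B$ the irreducible quotient of $\phi_{\delta_i}^*$. In the second case, exchange the roles of these two summands. In the third case, take the irreducible subobject and the irreducible quotient of the summand $[x,-x]_\rho$ given by Lemma 3.3. In each case $B/A$ is the total parameter of the new product, and the classical factor of that product is tempered. ∎

*Proof of Proposition 3.1.* By (L1) and induction in stages, it suffices to show that $\phi_\pi\geq_C\phi$ for every $\pi\in\mathcal C(\phi)$. For Archimedean $k$ and for $\mathrm{GL}_N$, this follows from (L1) and Theorem 2.3, because $\mathrm{IC}(\mathcal L_\pi)$ is supported on $\overline{C_{\phi_\pi}}$.

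In the remaining cases the three lemmas apply. We may pass to $\mathrm O(V)$, since every member of $\mathcal C(\phi)$ for $\mathrm{SO}(V)$ occurs in the restriction of a member for $\mathrm O(V)$. The Langlands classification gives an embedding
$$\pi\hookrightarrow\delta_1\times\cdots\times\delta_m\rtimes\sigma,\qquad e(\delta_1)\leq\cdots\leq e(\delta_m)<0,$$
where $\sigma$ is tempered and $\phi_\pi$ is given by (2.1).

List the terms of the segments of $\delta_1,\dots,\delta_m$ in order, each segment with decreasing exponents, as $\varrho_1,\dots,\varrho_n$. Then $\varrho_1\otimes\cdots\otimes\varrho_n\otimes\sigma$ occurs in a Jacquet module of $\pi$. Applying Lemma 3.4 $n$ times gives an increasing filtration of $\phi$ with successive quotients
$$\varrho_1,\dots,\varrho_n,\ \phi',\ \varrho_n^*,\dots,\varrho_1^*,$$
where $\sigma\in\mathcal C(\phi')$. By (L2), $\lambda_{\phi'}=\lambda_\sigma$.

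Group these quotients by segments. The resulting filtration satisfies the hypothesis of Lemma 3.2 for the sequence
$$\phi_{\delta_1},\dots,\phi_{\delta_m},\ \phi_\sigma,\ \phi_{\delta_m}^*,\dots,\phi_{\delta_1}^*.$$
The sum of this sequence is $\phi_\pi$, so $\phi_\pi\geq_C\phi$. ∎

## 4. Transfer of Arthur's stable characters

We next bound the parameters occurring in the endoscopic transfer of $\Theta_\psi$. Let $R_{\geq\phi}(G)$ be the span of the characters of the irreducible $\pi$ with $\phi_\pi\geq_C\phi$, viewed as linear forms on $\mathcal H(G)$. Proposition 3.1 and Lemma 2.2 give
$$L(\phi_1)\rtimes R_{\geq\phi_0}(G_0)\subseteq R_{\geq\phi_1\oplus\phi_0\oplus\phi_1^*}(G).\tag{4.1}$$
For quasi-split $G$, Proposition 3.1 also gives $\Theta_\phi\in R_{\geq\phi}(G)$.

**Lemma 4.1.** *Let $G$ be quasi-split. A finite sum $\sum_\phi n_\phi\Theta_\phi$ lies in $R_{\geq\phi_0}(G)$ if and only if $\phi\geq_C\phi_0$ whenever $n_\phi\neq0$.*

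*Proof.* Sufficiency is clear. For necessity, let $\phi$ be minimal among the parameters with $n_\phi\neq0$. A representation with parameter $\phi$ occurs in $\Theta_\phi$. By minimality, it occurs in no other term of the sum. Hence $\phi\geq_C\phi_0$. Every parameter with non-zero coefficient lies above a minimal one, so the lemma follows. ∎

**Proposition 4.2.** *Let $G$ be quasi-split. Then $\Theta_\psi\in R_{\geq\phi_\psi}(G)$ for every local Arthur parameter $\psi$.*

*Proof.* For $\mathrm{GL}_N$ this follows from Corollary 2.4(1). Otherwise, by (E1) and (4.1), we may assume that $\psi$ is a sum of distinct irreducible summands, each fixed by $*$. In particular, $\psi$ is bounded on $W_{k'}$. Write $\Theta_\psi=\sum_\phi n_\phi\Theta_\phi$. Twisted transfer gives the identity of twisted characters
$$\widetilde{\mathrm{tr}}\,L(\phi_\psi)=\sum_\phi n_\phi\,\widetilde{\mathrm{tr}}\,M(\phi).\tag{4.2}$$

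**Case 1: $k$ is non-Archimedean.** By Corollary 2.4(1), $\widetilde{\mathrm{tr}}\,M(\phi)$ is $\pm\widetilde{\mathrm{tr}}\,L(\phi)$ plus a combination of the $\widetilde{\mathrm{tr}}\,L(\phi')$ with $\phi'>_C\phi$. Let $\phi$ be minimal with $n_\phi\neq0$. Since $\xi$ is injective on $\Phi(G)$, the term $\widetilde{\mathrm{tr}}\,L(\phi)$ survives on the right of (4.2). Linear independence of twisted characters gives $\phi=\phi_\psi$. Now apply Lemma 4.1.

**Case 2: $k=\mathbb R$.** By [AAM24, AM22], $\Theta_\psi$ is the virtual character attached to $\psi$ in [ABV92], symmetrized in the even orthogonal case. In that character, the coefficient of $\pi$ is, up to sign, the multiplicity of the conormal bundle of $C_{\phi_\psi}$ in the characteristic cycle of $\mathrm{IC}(\mathcal L_\pi)$. It vanishes unless $C_{\phi_\psi}\subseteq\overline{C_{\phi_\pi}}$.

**Case 3: $k=\mathbb C$.** Here $\psi$ is trivial on $\mathbb C^\times$ and is a sum of representations $S_b$, with all $b$ of the same parity. Thus $\phi_\psi(z)=(z\bar z)^h$, where $\exp(2\pi ih)$ is central in $\widehat G$.

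By (4.2), every $\phi$ with $n_\phi\neq0$ has infinitesimal character $(h,h)$ after composition with $\xi$. The same holds before composition with $\xi$, because in the even orthogonal case $h$ has the eigenvalue $0$. The parameters with this infinitesimal character correspond to the $\widehat G$-orbits in $\widehat G/P\times\widehat G/P$, where $P$ is the parabolic subgroup defined by $h$. The parameter $\phi_\psi$ corresponds to the diagonal. This is the unique closed orbit, so it lies in every orbit closure. ∎

**Proposition 4.3.** *Let $G$ be any classical group over $k$, with endoscopic group $G'=G_1\times G_2$. Let $\psi_i$ be a local Arthur parameter of $G_i$. Then the linear form*
$$f\longmapsto(\Theta_{\psi_1}\otimes\Theta_{\psi_2})(f^{G'})$$
*lies in $R_{\geq\phi}(G)$, where $\phi=\phi_{\psi_1}\eta_1\oplus\phi_{\psi_2}\eta_2$.*

*Proof.* By Proposition 4.2 and Lemma 4.1, it suffices to treat $\Theta_{\phi_1}\otimes\Theta_{\phi_2}$ with $\phi_i\geq_C\phi_{\psi_i}$. Put $\phi'=\phi_1\eta_1\oplus\phi_2\eta_2$. By Lemma 2.2, $\phi'\geq_C\phi$.

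The character $\Theta_{\phi_1}\otimes\Theta_{\phi_2}$ is induced from an unramified twist of a stable tempered character of a Levi subgroup $M'$ of $G'$. Transfer commutes with parabolic induction. Hence the transfer is zero if no Levi subgroup of $G$ corresponds to $M'$.

Otherwise, let $M$ be the corresponding Levi subgroup. By (E2), the transfer is a combination of characters induced from essentially tempered representations of $M$ whose parameters map to $\phi'$. By Proposition 3.1, it lies in $R_{\geq\phi'}(G)\subseteq R_{\geq\phi}(G)$. ∎

## 5. Proof of Theorem 1.3(1) and Theorem 1.2

From now on, $G$ is a classical group over the number field $F$.

### 5.1. Global parameters and the trace formula

A cuspidal representation $\tau$ of $\mathrm{GL}_n(\mathbb A_E)$ with $\tau^*=\tau$ has a sign. It is determined by which of the symmetric and exterior square $L$-functions, or which of the two Asai $L$-functions, has a pole at $s=1$. Define the sign of $G$ to be $+1$ for symplectic and even orthogonal groups, $-1$ for odd orthogonal groups, and $(-1)^{N-1}$ for unitary groups.

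**Definition 5.1.** A *global parameter* of $G$ is a formal sum $\Sigma=\tau_1\boxplus\cdots\boxplus\tau_r$ of cuspidal representations of groups $\mathrm{GL}_{n_i}(\mathbb A_E)$, not necessarily unitary, with $\sum_in_i=N$, such that:

1. $\Sigma^*=\Sigma$;
2. each summand $\tau=\tau^*$ whose sign differs from that of $G$ has even multiplicity;
3. the product of the central characters is trivial if $G$ is symplectic, and is the discriminant character if $G$ is even orthogonal.

The localization $\Sigma_v=\bigoplus_i\phi_{\tau_{i,v}}$ belongs to $\Phi(G_v)$ ([Art13, §§1.4–1.5], [Mok15, §§2.4–2.5]).

If $\psi$ is a global Arthur parameter, not necessarily discrete, then (1.1) is a global parameter and $\Sigma_{\psi,v}=\phi_{\psi_v}$. If $\Sigma_1,\Sigma_2$ are global parameters of the factors of an elliptic endoscopic group, then $\Sigma_1\eta_1\boxplus\Sigma_2\eta_2$ is one of $G$. The twists by the $\eta_i$ correct the signs in the unitary case and the central character in the symplectic case.

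Write $c(\Sigma)$ and $c(\pi)$ for the families $(\Sigma_v)_v$ and $(\phi_{\pi_v})_v$, taken up to changes at finitely many places. By [JS81], $c(\Sigma)$ determines $\Sigma$.

**Theorem 5.2** ([Lan79a, Lemma 1 and Proposition 2]). *An irreducible admissible representation of a reductive adelic group is automorphic if and only if it is a constituent of some $\mathrm{Ind}\,\sigma$, with $\sigma$ a cuspidal representation of a Levi subgroup. The constituents of $\mathrm{Ind}\,\sigma$ are the products $\otimes_v\pi_v$ in which $\pi_v$ is a constituent of $\mathrm{Ind}\,\sigma_v$ for all $v$ and is spherical for almost all $v$.*

Let $t(\pi)$ be the norm of the imaginary part of the Archimedean infinitesimal character of $\pi$.

**Theorem 5.3** (Arthur, Mok). *Assume that $G$ is not split $\mathrm{SO}_2$, and fix $t$ and $c$. For $f=\otimes_vf_v$ with $f_v\in\mathcal H(G_v)$, there is an identity*
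$$\sum_\pi m(\pi)\,\mathrm{tr}\,\pi(f)+\sum_{\pi'}a(\pi')\,\mathrm{tr}\,\pi'(f)=\sum_{(G',\psi_1,\psi_2)}b(G',\psi_1,\psi_2)\prod_v(\Theta_{\psi_{1,v}}\otimes\Theta_{\psi_{2,v}})(f_v^{G'})\tag{5.1}$$
*with constant coefficients and the following properties.*

- *The first sum is over the discrete automorphic representations with invariants $(t,c)$, and $m(\pi)>0$ is the multiplicity.*
- *The second sum is over constituents, with invariants $(t,c)$, of representations induced from the discrete spectrum of proper Levi subgroups.*
- *Only finitely many terms on the left contribute once the level and the Archimedean $K$-types of $f$ are fixed.*
- *The sum on the right is finite. In each term, $G'=G_1\times G_2$ is an elliptic endoscopic group, $\psi_i$ is a global Arthur parameter of $G_i$, and $c(\Sigma_{\psi_1}\eta_1\boxplus\Sigma_{\psi_2}\eta_2)=c$.*

The left side is the $(t,c)$-part of the discrete part of the trace formula ([Art13, §3.1]). Its stabilization, which does not require $G$ to be quasi-split, is [Art13, Lemma 3.3.1]. The stable terms for the quasi-split groups $G_i$ are evaluated by [Art13, Proposition 3.4.1 and Theorem 4.1.2] and [Mok15, §4.3 and Theorem 5.1.2].

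### 5.2. The lower bound

*Proof of Theorem 1.3(1).* Suppose first that $\phi_{\pi_v}\geq_C\Sigma_v$ for all $v$. At almost all places both parameters have zero monodromy, and so they are equal. Hence $c(\Sigma)=c(\pi)$, which proves uniqueness.

We prove existence by induction on $\dim V$. The trivial group and split $\mathrm{SO}_2$ are immediate, so we exclude them.

**Step 1: induced representations.** Suppose that $\pi$ is a constituent of a representation induced from an automorphic representation of a proper Levi subgroup. By Theorem 5.2 and induction in stages, each $\pi_v$ is a constituent of
$$\tau_{1,v}\times\cdots\times\tau_{r,v}\rtimes\pi_{0,v},$$
where the $\tau_i$ are cuspidal and $\pi_0$ is an automorphic representation of a smaller classical group. Put
$$\Sigma=\Sigma_{\pi_0}\boxplus\tau_1\boxplus\tau_1^*\boxplus\cdots\boxplus\tau_r\boxplus\tau_r^*.$$
Proposition 3.1, Lemma 2.2 and the induction hypothesis give $\phi_{\pi_v}\geq_C\Sigma_v$ for all $v$.

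**Step 2: cuspidal representations.** By Theorem 5.2, only cuspidal $\pi$ remain. Such a $\pi$ occurs in the discrete spectrum, since the centre of $G$ is anisotropic. Apply (5.1) with $(t,c)=(t(\pi),c(\pi))$.

Let $T$ be any finite set of places, containing the Archimedean ones, outside which $G$, $\pi$ and the data on the right of (5.1) are unramified. Take $f_v$ to be the unit of the spherical Hecke algebra for $v\notin T$. At the places of $T$, fix a level and a finite set of $K$-types for which $\pi_T$ has non-zero vectors. In the even orthogonal case, choose them stable under the local reflections.

Now (5.1) is a linear relation among finitely many irreducible characters of $G(F_T)$. Those which are non-zero on our test functions are linearly independent, up to conjugation by the local reflections. The total coefficient of the class of $\pi_T$ in the first sum is positive. Therefore this class also occurs in the second sum or in a term on the right.

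If it occurs in the second sum, apply Step 1 to the corresponding $\pi'$ and take $\Sigma=\Sigma_{\pi'}$. If it occurs on the right, apply Proposition 4.3 at each $v\in T$ and take $\Sigma=\Sigma_{\psi_1}\eta_1\boxplus\Sigma_{\psi_2}\eta_2$. In both cases $\Sigma$ is a global parameter with
$$c(\Sigma)=c(\pi),\qquad \phi_{\pi_v}\geq_C\Sigma_v\quad\text{for all }v\in T.$$
The first condition determines $\Sigma$ independently of $T$. Since $T$ can be arbitrarily large, the inequality holds at every place. ∎

### 5.3. The transfer to $\mathrm{GL}_N$

*Proof of Theorem 1.2.* Write $\Sigma_\pi=\tau_1\boxplus\cdots\boxplus\tau_r$. Each $\tau_{i,v}$ is generic and hence equals its standard module. Therefore
$$I_v=\tau_{1,v}\times\cdots\times\tau_{r,v}$$
has the same constituents as $M(\Sigma_{\pi,v})$.

By Theorem 1.3(1), Lemma 2.2 and Corollary 2.4(1), the representation $L(\xi\circ\phi_{\pi_v})$ is a constituent of $I_v$ for every $v$. It is spherical for almost all $v$. By Theorem 5.2, the product of these representations is automorphic. ∎

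**Remark 5.4.**

1. The strong transfer is isobaric exactly when $\phi_{\pi_v}=\Sigma_{\pi,v}$ for all $v$.
2. For Theorem 1.2 alone, one may use the ordering pulled back from $\mathrm{GL}_N$ at every place. Case 1 of Proposition 4.2 then applies to all local fields. Thus Theorem 1.2 does not depend on [AAM24, AM22], or on Theorem 2.3 for $p$-adic groups other than $\mathrm{GL}_N$.

## 6. Automorphic $L$-packets and applications

In this section we prove the converse to the lower bound and draw two consequences.

### 6.1. Proof of Theorem 1.3(2)

Let $\Sigma_0$ contain one copy of each summand $\tau=\tau^*$ that has odd multiplicity in $\Sigma$. Then
$$\Sigma=\Sigma_0\boxplus\tau_1\boxplus\tau_1^*\boxplus\cdots\boxplus\tau_r\boxplus\tau_r^*$$
for some cuspidal representations $\tau_i$ of $\mathrm{GL}_{n_i}(\mathbb A_E)$. Since $G$ is quasi-split, it has a Levi subgroup $\prod_i\mathrm{Res}_{E/F}\mathrm{GL}_{n_i}\times G_0$. The sum $\Sigma_0$ is a global parameter of $G_0$, and its summands are distinct and have the sign of $G_0$.

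For any such parameter, automorphic descent ([GRS11, Theorem 3.1]) gives a globally generic cuspidal representation $\sigma$ of $G_0(\mathbb A)$ with $c(\sigma)=c(\Sigma_0)$. If $G_0$ is trivial or $\mathrm U_1$, the existence of $\sigma$ is immediate.

By Part (1), $\phi_{\sigma_v}\geq_C\Sigma_{0,v}$. The standard module $M(\Sigma_{0,v})$ of the general linear group is irreducible, being a product of unitary generic representations. Lemma 2.2 and Corollary 2.4(1) therefore give $\phi_{\sigma_v}=\Sigma_{0,v}$ for all $v$.

The generic representations $\sigma_v$ and $\tau_{i,v}$ equal their standard modules ([Vog78, HO13]). By (L1), the representation
$$J_v=\tau_{1,v}\times\cdots\times\tau_{r,v}\rtimes\sigma_v$$
is then, in the Grothendieck group, a sum of standard modules with parameter $\Sigma_v$. By the heredity of Whittaker models, one of these standard modules has a generic constituent.

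Corollary 2.4(2) now gives a constituent $\pi_v$ of $J_v$ with parameter $\phi_v$. At almost all places $\phi_v=\Sigma_v$ is unramified, and we take the spherical constituent. By Theorem 5.2, $\otimes_v\pi_v$ is automorphic. ∎

### 6.2. Endoscopic transfer and $L$-functions

*Proof of Theorem 1.4.* Let $\pi_1\otimes\pi_2$ be an automorphic representation of $H(\mathbb A)$. Then $\Sigma=\Sigma_{\pi_1}\eta_1\boxplus\Sigma_{\pi_2}\eta_2$ is a global parameter of $G$. By Theorem 1.3(1) and Lemma 2.2,
$$\phi_{\pi_{1,v}}\eta_{1,v}\oplus\phi_{\pi_{2,v}}\eta_{2,v}\geq_C\Sigma_v$$
for all $v$, with equality almost everywhere. Theorem 1.3(2) provides an automorphic representation of $G(\mathbb A)$ with these local parameters. ∎

*Proof of Corollary 1.5.* Put $\phi'_v=\phi_{\pi_v}\otimes\phi_{\pi'_v}$ and $\phi_v=\Sigma_{\pi,v}\otimes\Sigma_{\pi',v}$. Theorem 1.3(1) and Lemma 2.2 give $\phi'_v\geq_C\phi_v$, with equality almost everywhere. Hence $L(\phi'_v)$ is a constituent of $M(\phi_v)$.

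The Godement–Jacquet integrals of $L(\phi'_v)$ are thus among those of $M(\phi_v)$. The latter are entire multiples of $L(s,\phi_v)$, while $L(s,\phi'_v)$ is a finite sum of the former ([Jac79]). So $L(s,\phi'_v)/L(s,\phi_v)$ is entire, and it equals $1$ for almost all $v$.

Finally, $L(s,\Sigma_\pi\times\Sigma_{\pi'})$ is a finite product of completed Rankin–Selberg $L$-functions of cuspidal pairs. Each of these has at most two poles. ∎
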